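\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Int}{\operatorname{Int}}
\newcommand{\wn}{\operatorname{wn}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\FMod}{\operatorname{FMod}}
\newcommand{\OB}{\operatorname{OB}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Symplectic foliations on $5$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed connected oriented $5$--manifold with positive second
Betti number and arbitrary fundamental group carries a smooth codimension one
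symplectic foliation, or equivalently a regular Poisson structure of corank
one, if and only if it is almost contact. For simply connected $5$--manifolds
we solve the existence problem completely: every almost contact structure is
homotopic to a symplectic foliation. The foliations come from open books whose
pages are Lefschetz fibrations with closed fibers. The main step is to raise
the genus of a positive allowable Lefschetz fibration until its fiber can be
closed up without changing the $5$--manifold.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

In \cite{Th}, Thurston proved that every hyperplane field on a closed manifold
is homotopic to a foliation. A \emph{symplectic foliation} is a foliation
together with a $2$--form whose restriction to each leaf is symplectic. This
is the same thing as a regular Poisson structure. A codimension one symplectic
foliation on an oriented manifold determines an almost contact structure, and
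the existence problem asks whether every closed almost contact manifold
carries such a foliation. In dimension three, any oriented foliation will do.
There are $h$--principles in the open case \cite{Be, FF}, and the parallel
problem for contact structures was solved in \cite{CPP, BEM}.

For closed manifolds of dimension five, far less has been known. Mitsumatsu
\cite{Mi} found a leafwise symplectic form on Lawson's foliation of $S^5$, and
further examples are due to Mori \cite{Mo} and Osorno Torres \cite{Os}.
Gironella and Toussaint \cite{GT} constructed symplectic foliations on a large
family of simply connected $5$--manifolds. The general existence theorems of
\cite{BM, GT} produce only \emph{conformal} symplectic foliations, whose
leafwise forms need not be closed. Closely related are the Lefschetz
fibrations over $S^3$ constructed on $S^5$ in \cite{KKMM}, and on all simply
connected spin$^c$ $5$--manifolds by Iwakura \cite{Iw}.

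In this paper we settle the existence problem for all closed connected
oriented $5$--manifolds $M$ with $b_2(M)>0$, with no condition on the
fundamental group. Such a manifold has a codimension one symplectic foliation
if and only if its integral Stiefel--Whitney class $W_3(M)$ vanishes
(Corollary~\ref{cor1}). More precisely, we realize every almost contact
structure whose first Chern class violates the inequality
$|\langle c_1,A\rangle|\le\max\{0,-\chi(A)\}$ on some singular surface $A$
(Theorem~\ref{thm1}).

Our strategy resembles Saeki's construction of relative trisection maps
\cite{Sa}. There, the desired structure is pulled back from the disk by a map
whose boundary behavior is fixed in advance. Each obstacle is removed at the
price of raising the genus of the fibers, and this leads to a positive
allowable Lefschetz fibration (PALF) over a central disk. We work with a PALF
on the page of an open book on $M$. The boundary behavior that we want is a
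fibration by \emph{closed} surfaces, for then a Reeb component can be pulled
back to a neighborhood of the binding. In \cite{Sa},
the genus is raised across indefinite folds, which are
incompatible with a symplectic form; we use canceling Lefschetz handles
instead.

Capping off the fiber of a PALF, as Eliashberg \cite{El} and Etnyre--Fuller
\cite{EF} did in dimension four, changes $M$ by a surgery along a circle. In
Section~\ref{section3}, we show that this surgery can be undone if two
vanishing cycles cobound a pair of pants with the boundary of the fiber, and
we construct the foliation. In Section~\ref{section4}, we produce such a pair
of vanishing cycles on a fiber of large genus. The tool is a theorem of
Calderon and Salter \cite{CS} on framed mapping class groups. Winding numbers
were used to recognize the vanishing cycles of plane curve singularities in
\cite{PS}; here we must also deal with the fundamental group.

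In Section~\ref{section5}, we use fibers of genus one to complete the simply
connected case, where every almost contact structure turns out to be homotopic
to a symplectic foliation (Theorem~\ref{thm2}). We do not settle the problem
for manifolds with $b_2=0$ that are not simply connected.
Remark~\ref{rk:limit} explains why.

All manifolds, maps and foliations are of class $C^\infty$, and all foliations
have codimension one. A \emph{curve} on a surface is a simple closed curve,
and $t_c$ is the Dehn twist along $c$. We write $\nu(\cdot)$ for a closed
regular neighborhood and $g(\cdot)$ for the genus.

\section{Preliminaries}\label{section2}

We collect here the known results that we need on open books, Lefschetz
fibrations and framed surfaces.

An \emph{almost contact structure} on a closed oriented $5$--manifold $M$ is a
reduction of its structure group to $U(2)$. We have $SO(5)/U(2)=\C P^3$, whose
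only nonzero homotopy group in degrees at most $5$ is $\pi_2=\Z$. Such a
structure exists if and only if $W_3(M)=0$. The homotopy classes then form a
torsor over $H^2(M;\Z)$, and the action of $x$ changes $c_1$ by $2x$. Two
structures are homotopic if they are homotopic over a subcomplex $K$ such that
$(M,K)$ is $2$--connected.

Let $E$ be a compact oriented $4$--manifold and $\varphi$ a diffeomorphism
supported in $\Int E$. We write $\OB(E,\varphi)$ for the union of the mapping
torus of $\varphi$ and $\partial E\times D^2$. Diffeomorphisms are extended by
the identity to larger pages. An embedded sphere $L\subset\Int E$ with
self-intersection $-2$ has a smooth Dehn twist $\tau_L$. The following is the
smooth version of Giroux's stabilization \cite{Gi, vK}.

\begin{lem}\label{lem:stab}
Let $E'$ be the union of $E$ and a $2$--handle $H$. Let $L\subset\Int E'$ be a
sphere with self-intersection $-2$ that meets the cocore of $H$ transversely
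in one point. Then $\OB(E',\tau_L\varphi)\cong\OB(E,\varphi)$, by a
diffeomorphism that is the identity on a slightly shrunken page $E$.
\end{lem}

\begin{proof}
Attach $H\times D^2$ to $\OB(E,\varphi)\times[0,1]$ along a part of
$\partial E\times D^2$. This gives a cobordism to $\OB(E',\varphi)$ with one
$2$--handle, whose belt sphere meets each page in the cocore of $H$. Composing
the monodromy with $\tau_L$ amounts to attaching a $3$--handle along a copy of
$L$ in one page. The two handles cancel, and the cancellation takes place near
that page and the binding.
\end{proof}

A \emph{PALF} is a positive Lefschetz fibration $f:E\to D^2$ whose fiber is
connected with nonempty boundary and whose vanishing cycles are homologically
nontrivial. A $2$--form on a Lefschetz fibration is \emph{fiberwise positive}
if it is positive on the oriented tangent planes of the fibers at regular
points, and on all limits of such planes. This condition is convex. At a
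critical point it says that the form tames the local complex structure. A PALF
is \emph{symplectic} if it is equipped with a fiberwise positive symplectic
form which is a product near the boundary of the fibers. Every PALF has such a
form.

\begin{thm}[\cite{CPP, Gi, GP}]\label{thm:known}
Let $\xi$ be an almost contact structure on a closed connected oriented
$5$--manifold $M$. Then $M\cong\OB(E,\varphi)$, where $(E,\omega)$ is a
symplectic PALF and $\varphi$ is a symplectomorphism supported in $\Int E$.
Along a page, $\xi$ is homotopic to $(TE,\omega)$.
\end{thm}

Indeed, $\xi$ is homotopic to a contact structure by \cite{CPP}. By the
theorem of Giroux and Mohsen \cite{Gi} (see also \cite{HH}), this contact
structure is supported by an open book with Weinstein page and compactly
supported symplectic monodromy. By \cite{GP}, the page is deformation
equivalent to an exact symplectic PALF $E$, so that their completions are
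symplectomorphic. Conjugation by the Liouville flow moves the support of the
monodromy into $\Int E$.

We use two ways of enlarging a PALF.
\begin{itemize}
\item[(S1)] Attach a band to the fiber, and append a vanishing cycle that runs
over this band exactly once.
\item[(S2)] Append a copy of a curve that is already the vanishing cycle of
some vanishing path.
\end{itemize}
A \emph{stabilization} is the result of finitely many such operations.
Operation (S1) adds a canceling pair of handles. In (S2), the old and the new
thimble form a \emph{matching sphere} $L$, which runs once over the new
$2$--handle, and Lemma~\ref{lem:stab} applies. Thus, if $E'$ is a
stabilization of $E$, then
\begin{equation}\label{eq:stab}
\OB(E',\tau_{L_m}\cdots\tau_{L_1}\varphi)\cong\OB(E,\varphi)
\end{equation}
for certain matching spheres $L_1,\dots,L_m$.

For a PALF, let $\V$ be the set of all images of its vanishing cycles under
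the group generated by their Dehn twists. If $a,c\in\V$, then
$t_a^{\pm1}(c)\in\V$.

\begin{lem}\label{lem:append}
Any finite sequence of curves of $\V$ occurs at the end of the list of
vanishing cycles after finitely many operations \textup{(S2)}.
\end{lem}

\begin{proof}
If $a$ and $c$ can be appended, then we can append them consecutively in
either order. A Hurwitz move exhibits $t_a^{\pm1}(c)$ as a vanishing cycle, so
it can be appended as well. The lemma follows by induction.
\end{proof}

Now let $T$ be a compact connected oriented surface with nonempty boundary and
a \emph{framing}, that is, a nowhere zero vector field. An oriented curve $c$
has a winding number $\wn(c)\in\Z$. Winding numbers add under the oriented
resolution of a crossing, and the total winding number of the boundary of a
subsurface is its Euler characteristic. The winding numbers of two arcs with
the same ends differ by an integer. A curve is \emph{admissible} if it is
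nonseparating and has winding number zero. Let $\FMod(T)$ be the group of
mapping classes that fix $\partial T$ pointwise and preserve the framing up to
homotopy relative to $\partial T$.

If $g(T)\ge2$, then the framings with given boundary values form exactly two
orbits under the mapping class group \cite{RW, Ka}. They are distinguished by
an Arf invariant, which can be changed inside any subsurface of genus two.
This has the following standard consequences (cf.\ \cite[\S2]{CS}).
\begin{itemize}
\item[(F1)] If $g(T)\ge2$, then any two boundary points are joined by a
nonseparating arc with any of the possible winding numbers.
\item[(F2)] If $g(T)\ge3$, then $\FMod(T)$ is transitive on unoriented
admissible curves. It is also transitive on systems of disjoint arcs with
prescribed ends and winding numbers whose complement is connected and has
genus at least two.
\item[(F3)] If $g(T)\ge7$, then $T$ contains ten admissible curves that
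intersect according to the Dynkin diagram $E_{10}$. Their regular neighborhood
has genus five and connected boundary.
\end{itemize}
For (F1), one twists an arc along a curve of winding number one that crosses
it once. For (F2), one matches the curves or arcs by a diffeomorphism and then
applies the classification to their complement. For (F3), one uses two spare
handles to adjust the Arf invariant.

An \emph{assemblage} of $T$ consists of ten curves as in (F3), with regular
neighborhood $T_0$, and further curves $c_1,\dots,c_m$ of winding number zero,
subject to the following conditions. Setting $T_j=T_{j-1}\cup\nu(c_j)$, each
$c_j$ meets $T_{j-1}$ in a single nonseparating arc, and $T_m=T$ up to a
collar. By (F1) and (F3), every framed surface of genus at least seven has an
assemblage. We need the following case of \cite[Theorem~B(II)]{CS}.

\begin{thm}[Calderon--Salter]\label{thm:CS}
The Dehn twists along the curves of an assemblage of $T$ generate $\FMod(T)$.
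\end{thm}

Together with (F2), this gives the statement that we will actually use.

\begin{cor}\label{cor:CS}
Let $T$ be a subsurface of the fiber of a PALF. Suppose that, for some
framing, $T$ has an assemblage consisting of curves of $\V$. Then $\FMod(T)$
preserves $\V$, and every admissible curve of $T$ belongs to $\V$.
\end{cor}

\section{Construction of a symplectic foliation}\label{section3}

We can now state our main result.

\begin{thm}\label{thm1}
Let $\xi$ be an almost contact structure on a closed connected oriented
$5$--manifold $M$. Suppose that there is a continuous map of a closed
connected oriented surface $A$ to $M$ such that
\begin{equation}\label{eq:main}
|\langle c_1(\xi),A\rangle|>\max\{0,-\chi(A)\}.
\end{equation}
Then $\xi$ is homotopic to a symplectic foliation.
\end{thm}

\begin{defn}
A PALF is \emph{closable} if its fiber $P$ has connected boundary and there
are disjoint curves $c,c'\in\V$ such that $c\cup c'\cup\partial P$ bounds a
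pair of pants in $P$.
\end{defn}

The theorem rests on two propositions. The first one is proved in
Section~\ref{section4}.

\begin{prop}\label{prop1}
Let $E$ be a PALF. Suppose that there is a map of a closed connected oriented
surface $A$ to $E$ with $|\langle c_1(E),A\rangle|>\max\{0,-\chi(A)\}$. Then
$E$ has a closable stabilization.
\end{prop}

\begin{prop}\label{prop2}
Let $(E,\omega)$ be a symplectic PALF that has a closable stabilization. Let
$\varphi$ be a composition of symplectomorphisms supported in $\Int E$ and
Dehn twists along matching spheres. Then $\OB(E,\varphi)$ has a symplectic
foliation, one of whose leaves contains a slightly shrunken page $(E,\omega)$.
\end{prop}

\begin{proof}
We first close up the fiber. By Lemma~\ref{lem:append}, there is a
stabilization $E'$ of $E$, with fiber $P$, whose last two vanishing cycles
$c,c'$ cobound a pair of pants with $\partial P$. Put $F=P\cup\Delta$, where
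$\Delta$ is a disk, and let
$$f:X=E'\cup(\Delta\times D^2)\to D^2$$
be the resulting Lefschetz fibration with fiber $F$. All its vanishing cycles
are nonseparating. The piece $\Delta\times D^2$ is a $2$--handle, whose cocore
is the section through the center of $\Delta$.

In $F$, the curves $c$ and $c'$ cobound an annulus containing $\Delta$. The
isotopy from $c$ to $c'$ across this annulus joins the two thimbles into a
matching sphere, which meets the cocore transversely in one point. By
\eqref{eq:stab} and Lemma~\ref{lem:stab}, we have
$$\OB(E,\varphi)\cong\OB(X,\psi),$$
where $\psi$ is a composition of $\varphi$ and twists along matching spheres
of $f$.

Next, we extend $\omega$ over $X$ by the method of Thurston and Gompf
\cite[\S10.2]{GS}. If $\zeta$ is a closed fiberwise positive form and
$\beta\ge0$ is a $2$--form on $D^2$, then
\begin{equation}\label{eq:K}
(\zeta+Kf^*\beta)^2=\zeta^2+2K\,\zeta\wedge f^*\beta .
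\end{equation}
Here $\zeta^2>0$ at the critical points. The form $\zeta\wedge f^*\beta$ is
nonnegative, and it is positive at the regular points over $\{\beta>0\}$.
Hence $\zeta+Kf^*\beta$ is symplectic for large $K$, provided that $\zeta^2>0$
over $\{\beta=0\}$.

Let $D_0\subset\Int D^2$ be the base of $E$, and $\Sigma$ its fiber. Then
$f^{-1}(D_0)$ is the union of $E$ and $(F\setminus\Int\Sigma)\times D_0$, and
$\omega$ extends over the latter as a product. Since $X$ is obtained from
$f^{-1}(D_0)$ by attaching $2$--handles, this form extends to a closed form
$\zeta_0$ on $X$. It is fiberwise positive over a neighborhood $U_0$ of $D_0$.
Cover the rest of $D^2$ by small disks $U_i$ disjoint from $D_0$. Over each
$U_i$ there is a closed fiberwise positive form. As the fibers are
irreducible, we can rescale it so that it equals $\zeta_0+d\lambda_i$. Put
$\lambda_0=0$, and take a partition of unity $\{\kappa_i\}$ subordinate to the
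cover. Then $\zeta=\zeta_0+d\sum_i(\kappa_i\circ f)\lambda_i$ is fiberwise
positive and equals $\zeta_0$ over $D_0$. Apply \eqref{eq:K} with $\beta$
vanishing exactly on $D_0$. We obtain a fiberwise positive symplectic
extension of $\omega$ to $X$, which we again call $\omega$.

Consider the diffeomorphisms $\gamma$ supported in $\Int X$ such that $\omega$
and $\gamma^*\omega$ are joined by a path of symplectic forms that is constant
near $\partial X$. They form a group, which is invariant under isotopies
supported in $\Int X$. We claim that it contains $\psi$. It contains the
symplectomorphisms supported in $\Int E$, so it suffices to treat the twist
along a matching sphere. Such a twist is isotopic to a diffeomorphism $\gamma$
that covers the half twist along the matching arc and preserves the
orientations of the fibers (see \cite{AMP} and \cite[\S16]{Se}). The forms
$(1-s)\omega+s\gamma^*\omega$, $0\le s\le 1$, are therefore fiberwise
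positive, and they equal $\omega$ over a collar of $\partial D^2$. Let $\beta$
vanish exactly on a smaller collar. By \eqref{eq:K}, for large $K$ the three
segments joining
$$\omega,\qquad\omega+Kf^*\beta,\qquad\gamma^*\omega+Kf^*\beta,\qquad
\gamma^*\omega$$
form the required path. This proves the claim.

A path from $\omega$ to $\psi^*\omega$ turns the pages of the mapping torus of
$\psi$ into a symplectic foliation. It remains to extend it over
$Y\times D^2$, where $Y=\partial X$. This is Mitsumatsu's turbulization
\cite{Mi} (see also \cite{Os}), which in our situation goes as follows.

Let $\theta$ be the coordinate on the base of the fibration $Y\to S^1$, and
put $\sigma=\omega|_Y$. Then $\sigma$ is closed and positive on the fibers. By
the neighborhood theorem for hypersurfaces, $\omega=\sigma+dr\wedge d\theta$
on a collar $Y\times(-\varepsilon,0]$ with coordinate $r$. Let $(\rho,t)$ be
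polar coordinates on $D^2$, and continue $r$ as $1-\rho$. On $S^1\times D^2$
consider
$$\eta=u(\rho)\,d\theta+v(\rho)\,d\rho+w(\rho)\,dt .$$
Here $u$ is positive on $[0,1/2)$ and zero elsewhere, $w$ is positive on
$(1/2,1]$ and zero elsewhere, both are constant near $0$ and $1$, and $v$ is a
bump function at $1/2$. Then $\eta$ has no zeros, and $\eta\wedge d\eta=0$
because $uw'-wu'=0$. Choose a $2$--form $\mu$ on $S^1\times D^2$ such that
$\eta\wedge\mu$ has no zeros and $\mu=dr\wedge d\theta$ near the boundary.

Pull back $\eta$ and $\mu$ by the bundle projection
$Y\times D^2\to S^1\times D^2$. On each leaf of the resulting foliation, $\mu$
is closed, since it comes from a surface. Moreover,
$(\sigma+\mu)^2=2\sigma\wedge\mu$ is a volume form on each leaf. Thus
$\sigma+\mu$ is leafwise symplectic. Near $\rho=1$, both the foliation and the
form match those on the mapping torus.

The assertion about the page follows from the last part of
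Lemma~\ref{lem:stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm1}}]
Write $M=\OB(E,\varphi)$ as in Theorem~\ref{thm:known}. Since $E$ has no
handles of index greater than two, $M$ is obtained from $E\times[0,1]$ by
attaching handles of index at least three. So $(M,E)$ is $2$--connected, and
$A\to M$ can be deformed into the page. Propositions~\ref{prop1} and
\ref{prop2} give a symplectic foliation on $M$. Its almost contact structure
is homotopic to $\xi$ along a page, and hence on all of $M$.
\end{proof}

\begin{cor}\label{cor1}
A closed connected oriented $5$--manifold $M$ with $b_2(M)>0$ has a symplectic
foliation if and only if $W_3(M)=0$.
\end{cor}

\begin{proof}
The condition is necessary, since a symplectic foliation is an almost contact
structure. Conversely, take an almost contact structure $\xi$, a class
$x\in H^2(M;\Z)$ of infinite order, and a connected singular surface $A$ with
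$\langle x,A\rangle\ne0$. Acting on $\xi$ by a large multiple of $x$, we
achieve \eqref{eq:main}.
\end{proof}

For example, if $Z$ is any closed connected oriented $4$--manifold other than
a rational homology sphere, then $Z\times S^1$ has a symplectic foliation.

\begin{rk}\label{rk:limit}
The closed fiber $F$ above lies in a leaf, where it is symplectic and has
trivial normal bundle. Hence $\langle c_1,F\rangle=\chi(F)$. So, apart from
the case of equality, \eqref{eq:main} is necessary for our construction when
$g(F)\ge2$. If $b_2(M)=0$, then $F$ must be a torus, and $\pi_1(M)$ must be a
quotient of $\Z^2$. General manifolds with $b_2=0$ therefore need a different
construction.
\end{rk}

\section{Realizing curves as vanishing cycles}\label{section4}

This section is devoted to the proof of Proposition~\ref{prop1}. The idea is
to add to the fiber many copies of $A$ and a framed surface $S$. Inequality
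\eqref{eq:main} allows $S$ to have large genus, which gives us room to imitate
null homotopies in $E$ by embedded curves of $\V$.

After some operations (S1), the fiber $\Sigma$ of $E$ has connected boundary.
Its vanishing cycles $r_1,\dots,r_m$ are then nonseparating. Write $\Sigma$ as
a rectangle with bands $b_1,\dots,b_{2g(\Sigma)}$ attached to its top side.
The group $G=\pi_1(\Sigma)$ is free on the letters $b_i$. Fix a framing of
$\Sigma$ and orientations of the $r_j$. Up to an overall sign, $c_1(E)$ is
represented by the cocycle with value $\wn(r_j)$ on the $j$--th $2$--handle
(see \cite[\S4]{EF}).

We may assume that $A$ has genus $h\ge1$ and that
$|\langle c_1(E),A\rangle|>2h$. Indeed, if $A$ is a sphere, we precompose with
a map of degree three from the torus. Otherwise we pass to a connected triple
cover of $A$. Deform the map so that the complement of a disk in $A$ goes to
$\Sigma$. The disk then gives an identity in $G$ of the form
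\begin{equation}\label{eq:rel}
\prod_{i=1}^h[u_{2i-1},u_{2i}]=\prod_s g_s\,r_{j_s}^{\varepsilon_s}\,g_s^{-1},
\end{equation}
where the $u_i$ are nonempty words and $\varepsilon_s=\pm1$. The integer
$k_A=\sum_s\varepsilon_s\wn(r_{j_s})$ equals $\pm\langle c_1(E),A\rangle$.
Reversing the orientation of $A$ if necessary, we have
\begin{equation}\label{eq:kA}
k_A<-2h .
\end{equation}

We now define the new fiber. A \emph{block} is a rectangle with bands attached
to its top side, and its bottom side is its \emph{port}. The \emph{core} of a
band is extended vertically so that both its ends lie on the port. The
\emph{boundary arc} of a block with connected boundary has its ends on the
port and runs parallel to the rest of the boundary, with the boundary
orientation.

Let $R_0$ be the block whose left half is $\Sigma$ and whose right half is the
mirror image of $\Sigma$, with bands $\bar b_i$. Words in the letters
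$b_i,\bar b_i$ are mapped to $G$ by $\bar b_i\mapsto b_i$. The word spelled by
the boundary arc of $R_0$ maps to $1$. Let $R_1,\dots,R_n$ be blocks of genus
$h$, each with its own bands $x_1,\dots,x_{2h}$ and with boundary arc spelling
$\prod_i[x_{2i-1},x_{2i}]$. Let $S$ be a surface of large genus with connected
boundary. Glue the ports to disjoint arcs of $\partial S$, to get a surface
$$P=S\cup R_0\cup R_1\cup\dots\cup R_n$$
with connected boundary. Extend the framing of $\Sigma$ over $P$. The numbers
$n$ and $g(S)$ will be chosen at the end.

\begin{defn}
An oriented curve $c$ in $P$, transverse to the ports, is \emph{free} if
$c\cap S$ is a nonempty union of arcs with connected complement in $S$. The
arcs of $c$ in the blocks are its \emph{strands}. Its \emph{pattern} is the
cyclically ordered system of its oriented strands, up to isotopies of the
blocks that preserve the ports. A \emph{core pattern} is one whose strands are
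parallel copies of cores. It is determined by a cyclic word and by the order
of the strands across each band.
\end{defn}

By (F1), a pattern occurs for a free curve of any given winding number,
provided that $g(S)$ is large compared with the number of strands.

To $r_1,\dots,r_m$ we append the following vanishing cycles:
\begin{itemize}
\item[(a)] the curves of an assemblage of $S$;
\item[(b)] for each $i$, a free curve of winding number zero with core pattern
$b_i\bar b_i^{-1}$;
\item[(c)] for each band $x_i$ of each of $R_1,\dots,R_n$, a free curve of
winding number zero with a core pattern $x_iu_i^{-1}$.
\end{itemize}
Taken in order, each of these curves runs exactly once over one new band. So
they define a stabilization of $E$ with fiber $P$, and $\V$ refers to this
PALF from now on. Corollary~\ref{cor:CS} applies to $S$. We say that a pattern
is \emph{realized with winding number $k$} if some free curve with this
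pattern and this winding number belongs to $\V$.

\begin{lem}\label{lem:moves}
Suppose that $g(S)$ is large compared with the numbers of strands involved.
Let $\Pi$ be a pattern realized with winding number $k$.
\begin{enumerate}
\item Every free curve with pattern $\Pi$ and winding number $k$ belongs to
$\V$.
\item \textup{(Fusion)} Suppose that $\Pi$ has at least two strands, and that
the end of one strand and the beginning of the next are neighbors on a port.
Then the pattern obtained by joining these two strands is realized with
winding number $k$.
\item \textup{(Cancellation)} Suppose that $\Pi$ has at least three strands,
and that two consecutive ones are oppositely oriented parallel copies of an
arc, with no strand between them. Then the pattern obtained by deleting both
is realized with winding number $k$.
\item \textup{(Insertion)} Let $\Pi'$ be realized with winding number $k'$,
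and place its strands in any position disjoint from those of $\Pi$. Cut both
cyclic orders open at any places and concatenate them. The resulting pattern
is realized with winding number $k+k'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c\in\V$ realize $\Pi$, and let $\alpha_1,\dots,\alpha_\ell$ be its arcs
in $S$, numbered in any way. We first show, for $\ell\ge2$, that $\alpha_2$
can be rerouted at the cost of rerouting $\alpha_1$.

By applying (F1) four times, we find a chain of admissible curves
$e_1,\dots,e_4$ in $S$ with the following properties. The curve $e_1$ crosses
$\alpha_1$ once, the chain is otherwise disjoint from $c$, and the complement
in $S$ of $c\cup e_1\cup\dots\cup e_4$ is connected. Let
$$V=\nu(\alpha_1\cup e_1\cup\dots\cup e_4)\subset S,$$
a surface of genus two. Let $T$ be the complement in $S$ of a small open
neighborhood of $V\cup\alpha_3\cup\dots\cup\alpha_\ell$. Then $T$ is connected
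of genus at least seven, and $c\cap T=\alpha_2$ is nonseparating in $T$.

Put $U=T\cup\nu(c)\cup V$. Change the framing of $U$ along one strand of $c$,
so that $c$ gets winding number zero. An assemblage of $T$, followed by
$c,e_1,\dots,e_4$, is then an assemblage of $U$. Its curves other than $c$ are
admissible in $S$, so all its curves belong to $\V$. By
Corollary~\ref{cor:CS}, so does every admissible curve of $U$.

Now replace $\alpha_2$ by \emph{any} arc $\alpha_2'$ in $T$ with the same
ends. By (F1), we can replace $\alpha_1$ by a nonseparating arc $\alpha_1'$ of
$V$ so that the new curve $c'$ has the same winding number as $c$. The curve
$c'$ is nonseparating in $U$, because some curve in $V$ crosses it once. It
has winding number zero for the modified framing. Hence $c'\in\V$.

To prove (1), apply this with nonseparating arcs to
$\alpha_2,\dots,\alpha_\ell$ in turn. We obtain a free curve in $\V$ each of
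whose arcs has the same winding number as the corresponding arc of the given
curve. For $\ell=1$ this holds from the start. By (F2), the two curves differ
by an element of $\FMod(S)$, which preserves $\V$.

For (2), let $\alpha_2$ be the arc between the two neighboring points. Take
$\alpha_2'$ parallel to the port, and push it into the block. The arcs
$\alpha_1',\alpha_3,\dots,\alpha_\ell$ have connected complement, so the
result is free.

For (3), apply (2) and push the resulting trivial strand back into $S$. This
joins two arcs in $S$, and their complement remains connected.

For (4), use (F1) to choose free curves $c,c'$ with the given patterns and
winding numbers such that $S\setminus(c\cup c')$ is connected and $c$ crosses
$c'$ exactly once. We put the crossing on the two arcs at which the cyclic
orders are cut. Both curves belong to $\V$ by (1). Their oriented resolution
is $t_c^{\pm1}(c')\in\V$. It is free and has the required pattern and winding
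number.
\end{proof}

Below we use sequences of these moves that depend only on the original PALF
and on \eqref{eq:rel}, and that involve at most one of $R_1,\dots,R_n$ at a
time. The numbers of strands are thus bounded independently of $n$ and $g(S)$.
Accordingly, ``for large $g(S)$'' will always refer to a lower bound that is
\emph{independent of $n$}.

We note two consequences of Lemma~\ref{lem:moves}.

First, consider a strand $b_i^{\pm1}$ of a realized core pattern. Insert after
it the pattern (b), oriented so that it reads $b_i^{\mp1}\bar b_i^{\pm1}$.
Place the new $b_i$--strand next to the given one, and the new
$\bar b_i$--strand at any position across its band. After a cancellation, the
letter $b_i$ has been replaced by $\bar b_i$, and the winding number is
unchanged. The same works with $b_i$ and $\bar b_i$ exchanged. Doing this
twice moves a strand to any position across its band. Therefore:
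\begin{itemize}
\item[($*$)] In a realized core pattern, we may exchange $b_i$ and $\bar b_i$
in any letter, and we may reorder the strands across the bands of $R_0$ at
will.
\end{itemize}
In particular, we may speak of realized \emph{words} in $b_i,\bar b_i$.

Second, let $\gamma$ be an essential embedded arc in a block with ends on the
port. Isotope it so that it runs through the bands along cores. Its subarcs in
the rectangle are disjoint, and all but the first and the last have both ends
on the top side. Treating these subarcs from the innermost outwards, we see:
\begin{itemize}
\item[($**$)] The arc $\gamma$ is obtained by successive fusions from parallel
copies of cores that spell its word.
\end{itemize}

\begin{lem}\label{lem:words}
Let $N$ be the normal subgroup of $G\times\Z$ generated by the elements
$(r_j,\wn(r_j))$. Let $w$ be a nonempty word in $b_i,\bar b_i$ with
$(w,k)\in N$. Then, for large $g(S)$, the word $w$ is realized with winding
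number $k$.
\end{lem}

\begin{proof}
Consider the pairs $(w,k)$ that are realized for large $g(S)$. They are closed
under inversion, cyclic permutation and, by insertion, products. By ($*$) and
cancellation, we may delete two adjacent inverse letters, as long as the word
remains nonempty. By (b) and ($*$), the pair $(b_ib_i^{-1},0)$ is realized, so
we may also insert two adjacent inverse letters anywhere.

If nonempty words $w,w'$ in the $b_i$ are equal in $G$, then we can pass from
$w$ to $ww^{-1}w'$ by insertions, and from there to $w'$ by deletions. Hence
the realized pairs are exactly those that map to a certain normal subgroup of
$G\times\Z$. We must show that this subgroup contains $(r_j,\wn(r_j))$.

Since $r_j$ is nonseparating, there is an arc $\gamma$ in $\Sigma$, with ends
on the port, that crosses $r_j$ once. Put $\gamma'=t_{r_j}(\gamma)$. Let
$v,v'$ be the words of $\gamma,\gamma'$, and let $\bar v,\bar v'$ be the same
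words in the letters $\bar b_i$. The word $\bar v^{-1}v$ is realized with
winding number zero. Its barred strands lie in the right half of $R_0$, so
they do not obstruct fusions in the left half. By ($**$), the pattern
$\bar v^{-1}\gamma$ is realized by a curve $e$ of winding number zero. In the
same way, $\gamma'^{-1}\bar v'$ is realized with winding number zero.

The curve $e$ crosses $r_j$ exactly once. So $t_{r_j}(e)\in\V$ realizes the
pattern $\bar v^{-1}\gamma'$ with winding number $\varepsilon\wn(r_j)$, where
$\varepsilon=\pm1$ is such that $v^{-1}v'$ is conjugate to
$r_j^{\varepsilon}$. Insert $\gamma'^{-1}\bar v'$, and cancel the two copies
of $\gamma'$. This realizes $\bar v^{-1}\bar v'$ with winding number
$\varepsilon\wn(r_j)$, as required.
\end{proof}

\begin{lem}\label{lem:bdry}
For large $g(S)$ there are free curves $c_0,\dots,c_n\in\V$ such that the only
strand of $c_j$ is the boundary arc of $R_j$. Their winding numbers are
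$\wn(c_0)=0$ and $\wn(c_j)=k_A$ for $j\ge1$.
\end{lem}

\begin{proof}
The word of the boundary arc of $R_0$ maps to $1\in G$, so $c_0$ is given by
Lemma~\ref{lem:words} and ($**$).

Let $j\ge1$. By \eqref{eq:rel} and Lemma~\ref{lem:words}, the word
$\prod_i[u_{2i-1},u_{2i}]$ is realized with winding number $k_A$. After each
factor $u_i^{\pm1}$, insert the pattern (c) belonging to $R_j$, oriented so
that it reads $u_i^{\mp1}x_i^{\pm1}$. Then cancel $u_i^{\pm1}u_i^{\mp1}$ with
the help of ($*$). Each band $x_i$ receives two strands, from two different
insertions, so we may choose their order across the band. We choose it as for
the boundary arc of $R_j$, and apply ($**$).
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop1}}]
Let $n$ be even, and put
$$g(S)=1-2g(\Sigma)+\frac n2\,(-k_A-2h).$$
By \eqref{eq:kA}, this tends to infinity with $n$. We fix $n$ so large that
Lemma~\ref{lem:bdry} applies. Since $g(P)=g(S)+2g(\Sigma)+nh$, we have
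\begin{equation}\label{eq:chi}
\chi(P)=1-2g(P)=nk_A-1 .
\end{equation}

Let $S^+=S\cup\nu(c_0)\cup\dots\cup\nu(c_n)$. Change its framing along the
strands of the $c_j$, so that these curves get winding number zero. The
assemblage of $S$, followed by $c_0,\dots,c_n$, is an assemblage of $S^+$. By
Corollary~\ref{cor:CS}, every admissible curve of $S^+$ belongs to $\V$.

One boundary component $\delta$ of $S^+$ is parallel to $\partial P$. It runs
once along each boundary arc, in the same direction. Its winding number is
$\chi(P)$ for the original framing. By \eqref{eq:chi}, its winding number for
the modified framing is $\chi(P)-nk_A=-1$.

Take an admissible curve $c$ in $S$, and let $c'$ be a band sum of $c$ and
$\delta$ in $S^+$. Then $c'$ is nonseparating, and $c\cup c'\cup\delta$ bounds
a pair of pants. The winding numbers of its three boundary curves add up to
$-1$, so $c'$ is admissible in $S^+$. Hence $c,c'\in\V$, and our stabilization
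is closable.
\end{proof}

\section{Simply connected $5$--manifolds}\label{section5}

When $c_1=0$, Theorem~\ref{thm1} does not apply. However, a PALF whose fiber
is a one-holed torus is closable as soon as it has a vanishing cycle, since we
can take $c$ and $c'$ parallel to it. This suffices in the simply connected
case.

\begin{thm}\label{thm2}
Every almost contact structure $\xi$ on a closed simply connected
$5$--manifold $M$ is homotopic to a symplectic foliation.
\end{thm}

\begin{proof}
The group $H^2(M;\Z)$ is torsion free, and every class in $H_2(M;\Z)$ is
spherical. So if $c_1(\xi)\ne0$, then Theorem~\ref{thm1} applies with $A=S^2$.

Suppose that $c_1(\xi)=0$. This determines the homotopy class of $\xi$, and
$M$ is spin. By Smale's classification \cite{Sm}, a closed simply connected
spin $5$--manifold is determined by its second homology group, which has the
form
$$H_2(M;\Z)\cong\Z^d\oplus\bigoplus_{i=1}^s(\Z/k_i)^2 .$$

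Start with the PALF on $D^4$ whose fiber is a one-holed torus and whose two
vanishing cycles cross once. Their twists generate the mapping class group, so
$\V$ consists of all nonseparating curves. Choose two such curves $p,q$ with
algebraic intersection number two, and append them by Lemma~\ref{lem:append}.
Then append $s$ copies of the sequence $(p,q,p,q)$ and $d$ more copies of $p$.
Call the result $E$.

The manifold $E$ is simply connected and has connected boundary. Moreover,
$c_1(E)=0$, because all vanishing cycles have winding number zero for a
translation invariant framing of the torus. Each appended handle comes with a
matching sphere that runs once over it and otherwise only over earlier
handles. These spheres form a basis of $H=H_2(E;\Z)$.

In the $i$--th copy of $(p,q,p,q)$, we match the third curve with the first
and the fourth with the second. This gives basis spheres $v_i,v_i'$, whose
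matching arcs cross once. We orient them so that $v_i\cdot v_i'=-2$. Spheres
belonging to different copies are disjoint.

For a monodromy $\varphi$, the manifold $\OB(E,\varphi)$ is simply connected,
and its second homology group is the cokernel of the variation map
$$\var\varphi:H^*=H_2(E,\partial E;\Z)\to H,\qquad x\mapsto\varphi(x)-x .$$
We have $\tau_v(x)=x+(x\cdot v)v$. Put $z_i=v_i'-v_i$, which is orthogonal to
$v_i$ and to itself. If $x\cdot v_i=a$ and $x\cdot z_i=b$, then
$$\tau_{v_i}\tau_{v_i'}(x)=x-bv_i+(a+b)z_i,$$
and $(a,b)$ is replaced by $(a+2b,b)$. By induction,
$$(\tau_{v_i}\tau_{v_i'})^k(x)-x=-kb\,v_i+(ka+k^2b)z_i .$$
Hence the variation of $\varphi_0=\prod_i(\tau_{v_i}\tau_{v_i'})^{k_i}$ has
image $\bigoplus_ik_i(\Z v_i\oplus\Z v_i')$.

Suppose that $\varphi$ is a product of twists along basis spheres, and that
$v$ is a basis sphere which does not occur in it. Then
$$\var(\tau_v\varphi)(x)=\var\varphi(x)+(\varphi(x)\cdot v)\,v .$$
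The element of the dual basis corresponding to $v$ is sent to $v$. So the
image of $\var(\tau_v\varphi)$ is the sum of $\Z v$ and the image of
$\var\varphi$.

Now compose $\varphi_0$ with one twist along each of the remaining basis
spheres, except for the last $d$. The resulting monodromy $\varphi$ satisfies
$H_2(\OB(E,\varphi);\Z)\cong H_2(M;\Z)$. By Proposition~\ref{prop2},
$\OB(E,\varphi)$ has a symplectic foliation. Its first Chern class vanishes,
since restriction to the page is injective on $H^2$. So $\OB(E,\varphi)$ is
spin, and therefore diffeomorphic to $M$. Reversing the coorientation if
necessary, we obtain a symplectic foliation homotopic to $\xi$.
\end{proof}

\begin{cor}\label{cor2}
A closed simply connected $5$--manifold $M$ has a regular Poisson structure of
corank one if and only if $W_3(M)=0$.
\end{cor}

\end{document}
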